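\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmin}{h_{\min}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\abs}{abs}

\title{Periodic points and minimal entropy in an isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}
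\subjclass[2020]{37B40, 37C25, 55M20, 57R52, 19B28}
\keywords{periodic points, topological entropy, Nielsen theory, $K$-theory of endomorphisms, Smale diffeomorphism}

\begin{document}

\begin{abstract}
We determine the infimum of the topological entropy of the smooth diffeomorphisms in any isotopy class on any closed manifold of dimension at least six. It is a homotopy invariant: the growth rate of the shortest cellular maps homotopic to the iterates. It is also the infimal growth rate of periodic points among the Axiom A diffeomorphisms in the class. In particular, minimal entropy is homogeneous under iteration.

No hypothesis is made on the fundamental group. The obstruction to the formula is a class in algebraic $K$-theory, and we show that it vanishes using a marker theorem for paths in an arbitrary finitely generated group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

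\section{Introduction}

For a self-map $f$ of a closed manifold, the \textbf{Reidemeister trace} of $f^n$ is a homotopy invariant count of the $n$-periodic points. Malkiewich and Ponto \cite{MP} show that these traces, and the Fuller traces that refine them, all come from one class in topological restriction homology. In dimension at least three this class decides, for each $n$, whether the $n$-periodic points can be removed. In this paper we take up the asymptotic form of the question: how fast is the number of orbits forced to grow?

The usual measure of this growth is the topological entropy $h$. For an Axiom A diffeomorphism it is the exponential growth rate of the number of periodic points \cite{BowenA}. Let $f$ be a diffeomorphism of a closed connected manifold $M$. All diffeomorphisms in this paper are $C^\infty$. The \textbf{minimal entropy} of $f$ is
\[ \hmin(f)=\inf\{\,h(g)\mid g \text{ is a diffeomorphism isotopic to } f\,\}. \]
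Computing it is the quantitative form of Shub's problem of finding the simplest diffeomorphisms in an isotopy class \cite{Shub}. There are lower bounds from homology \cite{Yomdin}, the fundamental group \cite{BowenPi}, twisted cohomology \cite{Fried}, and the growth of Nielsen numbers \cite{Ivanov,Jiang}. On surfaces, Thurston's classification shows that the bound from the fundamental group is sharp \cite{FLP}. In higher dimensions, traces cannot be the whole answer. For instance, $f\times\id_{S^1}$ is isotopic to a diffeomorphism with no periodic points, whatever $f$ does to homology.

The invariant we need measures the size of the iterates themselves. Let $X$ be a finite CW complex with one $0$-cell, and put
\[ \Pi_1=\pi_1(X^1),\qquad \Pi_k=\pi_k(X^k,X^{k-1})\quad (k\geq 2). \]
A \textbf{letter} of $\Pi_1$ is a $1$-cell or its inverse. A letter of $\Pi_k$, for $k\ge2$, is a $\Pi_1$-translate of a $k$-cell or of its inverse. The letters generate $\Pi_k$, and we write $|z|$ for the word length of $z\in\Pi_k$. When $k\geq3$ this is the $\ell^1$-norm on the cellular $k$-chains of the universal cover. For a cellular map $c$, let $|c|$ be the maximum of $1$ and the lengths $|c_*e|$ of the images of the cells. Then $|cc'|\le|c||c'|$. For a self-map $f$ of $X$, define
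\[ \nu(f)=\min\{\,|c|\mid c \text{ is cellular and freely homotopic to } f\,\},\qquad
\rho(f)=\lim_{n\to\infty}\nu(f^n)^{1/n}. \]
Replacing $X$ by a homotopy equivalent complex changes $\nu$ by a bounded factor. So the \textbf{growth rate} $\rho(f)$ is defined for self-maps of $M$.

There is also a Riemannian measure of size, in the spirit of \cite{Gromov}. Fix a metric on $M$, and let $v(f)$ be the infimum of the volumes of the graphs of the diffeomorphisms isotopic to $f$. Our main result identifies all three quantities.

\begin{thm}[Corollary \ref{cor:lower} and Theorem \ref{thm:C}]\label{thm:main}
Let $f$ be a diffeomorphism of a closed connected manifold of dimension at least $6$. Then
\[ \hmin(f)\;=\;\log\max\{\rho(f),\rho(f^{-1})\}\;=\;\lim_{n\to\infty}\frac1n\log v(f^n). \]
The infimum defining $\hmin(f)$ can be taken over Smale diffeomorphisms.
\end{thm}

\noindent
A \textbf{Smale diffeomorphism} is a structurally stable Axiom A diffeomorphism with zero-dimensional nonwandering set. So Theorem \ref{thm:main} answers the question about periodic points for hyperbolic systems.

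\begin{cor}
For $f$ as in Theorem \ref{thm:main}, the infimum of $\limsup_n(\#\mathrm{Fix}\,g^n)^{1/n}$ over the Axiom A diffeomorphisms $g$ isotopic to $f$ is $\max\{\rho(f),\rho(f^{-1})\}$.
\end{cor}

\noindent
The following properties are immediate for $\rho$, and therefore hold for minimal entropy.

\begin{cor}
On closed connected manifolds of dimension at least $6$:
\begin{enumerate}
\item $\hmin(f^n)=|n|\,\hmin(f)$ for all $n\in\Z$. In particular, if a positive power of $f$ is homotopic to the identity, then $f$ is isotopic to diffeomorphisms of arbitrarily small entropy.
\item If $u\colon M\to M'$ is a homotopy equivalence and $uf\simeq f'u$, then $\hmin(f)=\hmin(f')$.
\item If $ff'\simeq f'f$, then $\hmin(ff')\le\hmin(f)+\hmin(f')$.
\end{enumerate}
\end{cor}

Shub and Sullivan \cite{SS} showed how to build Smale diffeomorphisms from matrices of intersection numbers of handles, and Maller \cite{Maller} developed their method for manifolds that are not simply connected. The difficulty is to find matrices that are nearly optimal. The closest result we know is that of Wang and Wilkinson \cite{WW}. For simply connected $M$ of dimension at least $6$, and $f$ of positive homological entropy, they find Smale diffeomorphisms isotopic to $f^n$ whose entropy exceeds the homological bound by at most a constant. They also decide when some power of $f$ has a Smale representative attaining that bound. Theorem \ref{thm:main} needs neither simple connectivity nor passage to a power. It does not say when the infimum is attained, and we do not treat dimensions $3$, $4$ and $5$.

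\subsection*{Clocks and $K$-theory}
By definition, a large iterate $f^L$ is homotopic to an efficient map. To make $f$ itself efficient we would like to apply this homotopy once every $L$ steps along each orbit. This requires a clock, and there is no clock on a periodic orbit of small period. The Fuller traces of \cite{MP} can force such orbits to exist.

We get around this in two stages. First we let each orbit read a clock from its own past trajectory in the universal cover. This works except where the trajectory is periodic on a large scale, and such trajectories reach very few fundamental domains. The outcome is a model of $f$ whose iterates spread slowly in the universal cover, but with uncontrolled multiplicities.

Then we remove the multiplicities algebraically. The periodic point invariants of $f$ come from its class in the $K$-theory of endomorphisms \cite{MP,CLMPZ}. We use the characteristic polynomial of this class, regarded as an element of $K_1$ of a ring of convergent integral power series. Modulo matrices near the identity it is an obstruction, analogous to that of Franks and Shub \cite{FS} for Morse--Smale diffeomorphisms. Unlike theirs, it always vanishes.

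\subsection*{Organization}
Section \ref{sec:lower} proves the lower bound, which is a standard consequence of Yomdin's theorem. The upper bound occupies the three parts of the paper. In Part \ref{part:clock} we construct the clocks. In Part \ref{part:K} we show that the obstruction vanishes. In Part \ref{part:handles} we realize the resulting algebra by handles. Only the last part uses the dimension hypothesis.

Throughout, $\pi=\pi_1(M)$, $m=\dim M$, and $\spr$ denotes the spectral radius. In estimates, $C$ is a constant that may change from line to line but does not depend on the number of iterates.

\section{The growth rate and the lower bound}\label{sec:lower}

We use the following standard description of words \cite{Whitehead}. If a map $(D^k,S^{k-1})\to(X^k,X^{k-1})$ is a local homeomorphism near the preimages of the centers of the $k$-cells, then its class is a word with one letter for each preimage. Conversely, given any word for its class, the map is homotopic rel boundary to a \textbf{tidy} one. A tidy map sends one small disc for each letter over the corresponding cell, and sends everything else to $X^{k-1}$.

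Let $g$ be a self-map of a compact connected polyhedron $Y$. Fix a compact set $D\subset\widetilde Y$ whose interior maps onto $Y$. The \textbf{spread} of $g$ and its growth rate are
\[ \sigma(g)=\#\{\gamma\in\pi_1(Y)\mid \tilde g(D)\cap\gamma D\ne\emptyset\},\qquad \sigma_\infty(g)=\lim_{n\to\infty}\sigma(g^n)^{1/n}. \]
The spread is submultiplicative and independent of the lift $\tilde g$. Changing $D$ changes it by a bounded factor.

\begin{lem}\label{lem:efficient}
Let $b\colon X\to X$ be a cellular model of $f\colon M\to M$, and let $\lambda>\rho(f)$. There are arbitrarily large $L$ such that
\begin{enumerate}
\item $b^L$ is based homotopic to a cellular map $c$ with $|c|\le\lambda^L$, and
\item $f^L$ is homotopic to a map $c'\colon M\to M$ with $\sigma(c')\le\lambda^L$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $l$ and a cellular map $c_0$, freely homotopic to $b^l$, with $|c_0|<\lambda^l$. We take $L=nl$ with $n$ large.

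Let $w\in\Pi_1$ represent the track of the base point under the homotopy. Then $c_0^n$ is homotopic to $b^{nl}$ with track a product of the words $c_{0*}^iw$ for $0\le i<n$. Dragging the base point back along this loop changes the image of each cell by the action of the loop. This does not affect lengths in $\Pi_k$ for $k\ge2$, and it adds at most $2n|w||c_0|^n$ to lengths in $\Pi_1$. This proves (1).

For (2), make $c_0$ tidy on each cell, by induction on the skeleta. The image of a $k$-cell of $\widetilde X$ then meets at most $|c_0|$ open $k$-cells and a bounded number of cells of lower dimension. Hence $\sigma(c_0^n)\le Cn^{\dim X}|c_0|^n$. Moving $c_0^n$ to $M$ by a fixed homotopy equivalence costs another bounded factor.
\end{proof}

\begin{prop}\label{prop:volume}
There is a constant $C$ such that $\nu(g)\le C\Vol(\gr g)$ for every smooth map $g\colon M\to M$.
\end{prop}

\begin{proof}
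Fix a smooth triangulation of $M$. Composing the flows of finitely many vector fields that span $TM$ gives diffeomorphisms $\alpha_p$, for $p$ in a closed ball $U$, such that $p\mapsto\alpha_p(x)$ is a submersion for each $x$. Let $Z$ be a product of two simplices of the barycentric subdivision. The map
\[ U\times U\times Z\to M\times M,\qquad (p,q,x,y)\mapsto(\alpha_px,\alpha_qy) \]
is a submersion with compact domain. So the preimage of the graph of $g$ has volume at most $C\Vol(\gr g)$. By the area formula and Sard's theorem, we can choose $p$ and $q$ so that the graph of $g'=\alpha_q^{-1}g\alpha_p$ misses every $Z$ of dimension less than $m$, and meets those of dimension $m$ transversely in at most $C\Vol(\gr g)$ points. In particular, $g'$ carries the $k$-skeleton off the dual $(m-k-1)$-skeleton, and the same bound holds for its intersections with the dual $(m-k)$-cells.

Let $r\colon M\to M$ replace the barycentric coordinates $x_v$ by $(x_v-(1-\eps)\max_wx_w)_+$ and renormalize. It is homotopic to the identity. The dual $(m-k-1)$-skeleton is the set where at least $k+2$ coordinates are maximal, so $rg'$ is cellular for small $\eps$. The preimage under $r$ of the barycenter of a simplex lies in the dual cell. So on the $k$-skeleton, $rg'$ hits the barycenters of the $k$-simplices at most $C\Vol(\gr g)$ times, each time as a local homeomorphism. Collapsing a maximal tree gives the result.
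\end{proof}

\begin{cor}\label{cor:lower}
For a diffeomorphism $f$ of a closed connected manifold of any dimension,
\[ \log\max\{\rho(f),\rho(f^{-1})\}\le\liminf_{n}\frac1n\log v(f^n)\le\limsup_n\frac1n\log v(f^n)\le\hmin(f). \]
\end{cor}

\begin{proof}
The graphs of a diffeomorphism and its inverse have the same volume, so the first inequality follows from Proposition \ref{prop:volume}. Yomdin's theorem \cite{Yomdin} says that the exponential growth rate of the volume of a compact smooth submanifold under a $C^\infty$ map is at most the entropy. Apply it to $\id\times g$ and the diagonal of $M\times M$, for each $g$ isotopic to $f$.
\end{proof}

\begin{example}\hfill
\begin{enumerate}
\item If $M$ is simply connected, take $X$ without $1$-cells. Then $\Pi_*$ is the cellular chain complex, and all chain homotopies are realized by homotopies. The chain homotopy classes of self-maps form a finitely generated group, detected modulo torsion by real homology. So $\rho(f)$ is the spectral radius of $f$ on $H_*(M;\R)$.
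\item Let $K$ be a finite presentation complex for any group $\pi$, and let $u\in GL_d(\Z\pi)$ be a product of elementary matrices. Let $M$ be the boundary of a regular neighborhood of $K\vee\bigvee_dS^4$ in $\R^{11}$. Sliding $4$-handles according to $u$ gives a diffeomorphism $f$ of $M$. By duality, $f$ acts on cells by the identity in dimensions $0,1,2,8,9,10$, by $u$ in dimension $4$, and by the conjugate transpose of $u^{-1}$ in dimension $6$. There are no other cells. So $e^{\hmin(f)}$ is the larger of the spectral radii of $u$ and $u^{-1}$ over the Banach algebra $\ell^1(\pi)$.
\end{enumerate}
\end{example}

\part{Building a clock}\label{part:clock}

In this part we show that, after thickening $M$, the efficiency of a large iterate can be shared among all the iterates, as long as multiplicities are ignored.

\begin{thmx}\label{thm:A}
Let $f$ be a diffeomorphism of a closed connected manifold $M$, and let $\lambda>\rho(f)$. There are a cube $Q$ and a continuous self-map $g$ of $M\times Q$, homotopic to $f\times\id_Q$, with $\sigma_\infty(g)<\lambda$.
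\end{thmx}

\section{Markers for paths in a group}\label{sec:markers}

Let $\Gamma$ be a nontrivial group with a finite symmetric generating set $S$ containing $1$, and let $d$ be the left-invariant word metric. A \textbf{path} is a sequence $(v_s)$ in $\Gamma$ with $d(v_s,v_{s+1})\le1$. A \textbf{diffuse path} is a sequence $\omega=(\omega_s)_{s\in\Z}$ of probability measures on $\Gamma$ such that each set $\supp\omega_s\cup\supp\omega_{s+1}$ has diameter at most $1$. We give each coordinate the $\ell^1$-topology. A \textbf{sample} of $\omega$ is a sequence $v$ with $v_s\in\supp\omega_s$. Every sample is a path, and every path is a diffuse path.

\begin{thm}[Step 1 of Theorem \ref{thm:A}]\label{thm:marker}
Let $\delta>0$. For every large $N$ there are an integer $T$, a set $\cP\subset\Gamma$ with $\#\cP\le e^{\delta N}$, and continuous functions $\theta_s(\omega)\in[0,1]$, for $s\in\Z$, with the following properties.
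\begin{enumerate}
\item The sequence $(\theta_s)$ is invariant under left translation of $\omega$ and commutes with shifts of time, and $\theta_s$ depends only on $\omega_{s-T},\dots,\omega_{s+T}$.
\item Among any $N$ consecutive integers $s$, at most $\delta N$ have $\theta_s(\omega)>0$.
\item If $v$ is a sample of $\omega$ and $v_s^{-1}v_{s+N}\notin\cP$, then $\theta_{s'}(\omega)=1$ for some $s'$ with $|s'-s|\le T$.
\end{enumerate}
\end{thm}

For genuine paths this is a version of Krieger's marker lemma \cite{Krieger}. The difficulty is continuity, since a diffuse path has free real parameters at every time. We compare paths by their average distance, which sampling changes by only about $N^{-1/2}$. This use of a transportation distance, with a square root gain, is adapted from the sparse-chain theorem in OpenAI's proof of the Bass trace conjecture \cite{Bass}, although we do not use that theorem. We break ties by exponential shifts, as in \cite{MPX}, and the sampling argument is an instance of Maurey's empirical method.

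Choose $0<\eta\le1/8$ with $28\eta\log\#S\le\delta$. Put $R=\lfloor\eta N\rfloor$, and let $\cP$ be the set of products $ac^jb$ in which $0\le j\le N$ and $a,b,c$ have length at most $9\eta N$. For large $N$,
\[ \#\cP\le(N+1)(\#S)^{27\eta N}\le e^{\delta N}. \]
A \textbf{shape} $\zeta$ is an orbit, under left translation, of finite paths $z=(z_0,\dots,z_N)$ with $z_0^{-1}z_N\notin\cP$. There are at most $(\#S)^N$ shapes. If there are none, we take $\theta=0$. Otherwise define
\[ d_s(\omega,z)=\frac1{N+1}\sum_{i=0}^N\sum_{\gamma\in\Gamma}\omega_{s+i}(\gamma)\,d(\gamma,z_i). \]
We say that $\zeta$ \textbf{occurs} at time $s$ if $d_s(\omega,z)\le\eta^2N$ for some $z\in\zeta$.

\begin{lem}\label{lem:isolated}
For large $N$, no shape occurs at two times whose difference lies in $[R/2,4R]$.
\end{lem}

\begin{proof}
Suppose that $z$ gives an occurrence at $s$, and $\gamma z$ gives one at $s+\tau$, where $R/2\le\tau\le4R$. Put $e_i=d(z_{i+\tau},\gamma z_i)$ for $0\le i\le N-\tau$. The triangle inequality gives $\sum_ie_i\le2\eta^2N(N+1)$. So for some $i\in[0,\tau)$,
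\[ e_i+e_{i+\tau}+e_{i+2\tau}+\cdots\le2\eta^2N(N+1)/\tau\le5\eta N. \]
Let $j\ge1$ be maximal with $i+j\tau\le N$. By left invariance, $d(z_{i+j\tau},\gamma^jz_i)\le5\eta N$. The three elements
\[ a=z_0^{-1}z_i,\qquad c=z_i^{-1}\gamma z_i,\qquad b=(\gamma^jz_i)^{-1}z_N \]
therefore have length at most $\tau+5\eta N\le9\eta N$. But $z_0^{-1}z_N=ac^jb$, contrary to the definition of a shape.
\end{proof}

Let $\alpha=1+\log\#S$. Given numbers $\xi_\zeta\in[0,\alpha N]$ and $\beta>0$, define weights for each finite set of times $J$ by
\[ w_\zeta(s)=e^{\xi_\zeta}\sum_{z\in\zeta}e^{-\beta d_s(\omega,z)},\qquad W_\zeta(J)=\sum_{s\in J}w_\zeta(s),\qquad W(J)=\max_\zeta W_\zeta(J). \]
We write $W_\zeta(J;\omega)$ when we need to display $\omega$. If $d_s(\omega,z)\le y$ and $v$ is a sample of $\omega$, then $d(z_0,v_s)\le y+2N+1$. So at most $(\#S)^{y+2N+1}$ paths $z\in\zeta$ have $d_s(\omega,z)\le y$. We can therefore fix $\beta$, depending only on $\eta$ and $S$, such that for all large $N$ the series converge uniformly and
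\begin{equation}\label{eq:weights}
w_\zeta(s)\le e^{4\alpha N}\ \text{ always},\qquad w_\zeta(s)\le e^{-N}\ \text{ if $\zeta$ does not occur at $s$}.
\end{equation}
Say that $\zeta$ \textbf{leads} on $J$ if $W_\zeta(J)\ge e^{-2/N^2}W(J)$. Put $k=\lceil N/\sqrt{\log N}\rceil$.

\begin{lem}\label{lem:ties}
For large $N$ the $\xi_\zeta$ can be chosen so that, for every diffuse path and every interval $J$ of $3R$ integers, fewer than $2k$ shapes lead on $J$.
\end{lem}

\begin{proof}
By shift invariance we may fix $J$. Choose the $\xi_\zeta$ independently, with density $e^{-x}$ on $[0,\infty)$. With probability at least $1-e^{-N}$ they all lie in $[0,\alpha N]$.

First consider a genuine path $v$. Then $\log W_\zeta(J;v)=\xi_\zeta+a_\zeta$, where $a_\zeta$ is not random. By left invariance, there are at most $(\#S)^{2N}$ possibilities for the family $(a_\zeta)$. Put $\eps=3e^{2\beta}N^{-1/2}$, and consider the levels
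\[ y\in\eps\Z,\qquad |y-\max_\zeta a_\zeta|\le\alpha N+\beta+1. \]
Call $\zeta$ \emph{tied} if $|\xi_\zeta+a_\zeta-y|\le2\eps$, and \emph{high} if $\xi_\zeta+a_\zeta>y+\beta+1$. Call $(v,y)$ \emph{bad} if at least $k$ shapes are tied and none is high. For large $N$,
\[ \Pr(\zeta\text{ is tied})\le4\eps e^{\beta+2}\Pr(\zeta\text{ is high}). \]
Indeed, if $a_\zeta>y+\beta+1$ the left side is zero. Otherwise the probability of being high is $e^{a_\zeta-y-\beta-1}$, and the probability of being tied is at most $4\eps e^{a_\zeta-y+2\eps}$. Now condition on the set of shapes that are tied or high. For $(v,y)$ to be bad, this set must have at least $k$ members, all of them tied. By independence, this has probability at most $(4\eps e^{\beta+2})^k$. So the probability that some pair is bad is at most
\[ (\#S)^{2N}\cdot O(N^{3/2})\cdot\bigl(12e^{3\beta+2}N^{-1/2}\bigr)^k, \]
which tends to zero. Fix $\xi_\zeta\in[0,\alpha N]$ for which no pair is bad.

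Now suppose that $2k$ shapes lead on $J$ for a diffuse path $\omega$. Choose a random sample $v$, with the $v_s$ independent and distributed according to $\omega_s$. For each $s$ and $z$, the difference $Y=d_s(v,z)-d_s(\omega,z)$ is an average of $N+1$ independent centered variables bounded by $1$. So $|Y|\le1$ and $\mathbb E|Y|\le N^{-1/2}$. The ratio $q_\zeta=W_\zeta(J;v)/W_\zeta(J;\omega)$ is a convex combination of the variables $e^{-\beta Y}$, with coefficients that do not depend on $v$. Hence
\[ |\log q_\zeta|\le\beta,\qquad \mathbb E|\log q_\zeta|\le e^\beta\,\mathbb E|q_\zeta-1|\le e^{2\beta}N^{-1/2}. \]
By Markov's inequality, there is a sample $v$ for which $k$ of the leading shapes have $|\log q_\zeta|\le2e^{2\beta}N^{-1/2}$. Take $y\in\eps\Z$ within $\eps$ of $\log W(J;\omega)$. This level is in the allowed range, those $k$ shapes are tied, and no shape is high. So $(v,y)$ is bad, a contradiction.
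\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marker}]
Put $I_s=[s-R,s+R]$ and $I_s^+=[s-2R,s+2R]$. Let
\[ b_\zeta(J)=W_\zeta(J)^{-1}\sum_{s\in J}s\,w_\zeta(s) \]
be the barycenter of the weight of $\zeta$ on $J$. Let $\kappa$ equal $1$ on $[0,1]$, equal $0$ on $[2,\infty)$, and be linear in between. Define
\[ \theta_s=\max_\zeta\ \kappa\bigl(|b_\zeta(I_s)-s|\bigr)\cdot\kappa\Bigl(N^2\log\frac{W(I_s^+)}{W_\zeta(I_s)}\Bigr). \]
This is continuous, and it satisfies (1) for any $T\ge2N$.

For (2), let $I$ be an interval of $R$ integers, and let $J=\bigcup_{s\in I}I_s$. Then $J$ has $3R$ elements, and $I_s\subset J\subset I_s^+$ for $s\in I$. Suppose that $\zeta$ contributes a positive term to $\theta_s$ for some $s\in I$. Then $W_\zeta(I_s)\ge e^{-2/N^2}W(J)$. So $\zeta$ leads on $J$, and $I_s$ carries all but a fraction $2/N^2$ of $W_\zeta(J)$. It follows that $|b_\zeta(J)-b_\zeta(I_s)|\le1$, and hence $|b_\zeta(J)-s|\le3$. Each leading shape thus accounts for at most $7$ values of $s$. By Lemma \ref{lem:ties}, at most $14k$ elements of $I$ have $\theta_s>0$. Since $k/R\to0$, this gives (2).

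For (3), we first prove the following claim.
\begin{quote}
If $W(I_s^+)\ge e^{-\beta}$, there is an $s'$ with $|s'-s|\le3R$ such that either $\theta_{s'}=1$ or $W(I_{s'}^+)\ge e^{1/(2N^2)}W(I_s^+)$.
\end{quote}
Let $\zeta$ attain the maximum $W(I_s^+)$. By \eqref{eq:weights}, it occurs at some $s_1\in I_s^+$. Let $U$ be the set of integers at distance less than $R/2$ from $s_1$, and let $U^+=[s_1-4R,s_1+4R]\supset I_s^+$. By Lemma \ref{lem:isolated} and \eqref{eq:weights}, $W_\zeta(U^+\setminus U)\le Ne^{-N}$. Let $s'\in U$ be an integer nearest to $b_\zeta(U)$. Then $U\subset I_{s'}\subset U^+$, so for large $N$,
\[ |b_\zeta(I_{s'})-s'|\le1,\qquad W_\zeta(I_{s'})\ge e^{-1/(2N^2)}W(I_s^+). \]
If $\theta_{s'}<1$, then $W(I_{s'}^+)>e^{1/N^2}W_\zeta(I_{s'})$. This proves the claim.

Under the hypothesis of (3), the path $z=(v_s,\dots,v_{s+N})$ belongs to a shape, and $d_s(\omega,z)\le1$. So $W(I_s^+)\ge e^{-\beta}$. Apply the claim repeatedly. By \eqref{eq:weights}, after $O(N^3)$ applications we must reach a time with $\theta_{s'}=1$. So $T=N^5$ works.
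\end{proof}

\section{From markers to maps}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a lift $\tilde f$, and define the automorphism $\phi$ of $\pi$ by $\tilde f(\gamma x)=\phi(\gamma)\tilde f(x)$. Let
\[ \Gamma=\langle\,\pi,t\mid t\gamma t^{-1}=\phi(\gamma)\,\rangle. \]
Choose a continuous function $\chi\colon\widetilde M\to[0,1]$, with compact support $D$, such that $\sum_{\gamma\in\pi}\chi(\gamma^{-1}x)=1$.

\smallskip
\emph{A controlled system.} Pick $\rho(f)<\lambda_0<\lambda$. By Lemma \ref{lem:efficient} there are $L$ and $c\simeq f^L$ with
\[ \sigma(c)\le\lambda_0^L,\qquad 3^{1/L}\lambda_0<\lambda. \]
Let $\psi_a$, for $a\in[0,1]$, be a homotopy from the identity to $cf^{-L}$, and put $f_a=\psi_af$. Then $f_0=f$ and $f_1f_0^{L-1}=c$. Lift the homotopy $f_a$ starting from $\tilde f$.

A \textbf{trajectory} is a sequence $(x_s,a_s)$ in $M\times[0,1]$ with $x_{s+1}=f_{a_s}(x_s)$. We call $a_s$ the \textbf{control}. Lift the trajectory to $\widetilde M$, and define probability measures on $\Gamma$ by
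\[ \omega_s(t^{-s}\gamma)=\chi(\gamma^{-1}\tilde x_s)\qquad(\gamma\in\pi). \]
Changing the lift changes $\omega$ by a left translation, and moving the origin of time changes it by a shift and a left translation. If $v_s\in\supp\omega_s$ for all $s$, then
\begin{equation}\label{eq:increment}
v_s^{-1}v_{s+l}=t^{-l}\gamma\quad\text{for some $\gamma$ such that}\quad \tilde f_{a_{s+l-1}}\cdots\tilde f_{a_s}(D)\cap\gamma D\ne\emptyset.
\end{equation}
The cases $l=0,1$ give a finite generating set $S$ for which every trajectory defines a diffuse path. Choose $\delta>0$ with
\begin{equation}\label{eq:delta}
3^{1/L}\lambda_0\,e^{\delta}\,(3\,\#S)^{4L\delta}<\lambda,
\end{equation}
and apply Theorem \ref{thm:marker} with $N\ge L$. Finally, choose an integer $K\ge(2T+N+2L+1)/\delta$ and a number $\eps\in(0,1)$ with $(1-\eps)^{-2}\le1+K^{-2}$.

\smallskip
\emph{The feedback rule.} Call $j$ a \textbf{mark} if $\theta_j>0$. We let the marks compete for later times, in a one-sided variant of the Voronoi tilings of \cite{GLT}. Put
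\[ u_j(s)=\theta_j\cdot\bigl(K+1-(s-T-j)\bigr)\quad\text{if }1\le s-T-j\le K, \]
and $u_j(s)=0$ otherwise. Let $u(s)=\max_ju_j(s)$. The rule is
\begin{equation}\label{eq:rule}
a_s=\min\Bigl\{1,\ \eps^{-1}\sum_{j\equiv s\bmod L}\bigl(u_j(s)-(1-\eps)u(s)\bigr)_+\Bigr\}.
\end{equation}
The right side is a fixed continuous function of the previous $T'=2T+K$ terms of the trajectory. Embed $M\times[0,1]$ in a cube $Q_0$, and put $Q=Q_0^{T'}$. The trajectories of length $T'$, listed in reverse order, form a closed subset of $Q$. By Tietze's theorem the rule extends to a continuous function $a\colon Q\to[0,1]$. For $q=(q_1,\dots,q_{T'})$, define
\[ g(x,q)=\bigl(f_{a(q)}(x),\,(x,a(q)),\,q_1,\dots,q_{T'-1}\bigr). \]
This map is homotopic to $f\times\id_Q$. A forward orbit of $g$ gives a trajectory, which we extend to negative times with control $0$. It satisfies \eqref{eq:rule} for all $s\ge T'$.

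\smallskip
\emph{Dividing an orbit into blocks.} Fix such a trajectory and a sample $v$ of its diffuse path. A \textbf{clocked block} is a run of $L$ steps with controls $0,\dots,0,1$. A \textbf{periodic block} is a run of steps from $s$ to $s+N$ with $v_s^{-1}v_{s+N}\in\cP$. We claim that the first $n$ steps can be divided into clocked blocks, periodic blocks, and at most $4L\delta n+C$ single steps, where $C$ does not depend on the orbit.

Let $J(s)=\{j\mid u_j(s)>(1-\eps)u(s)\}$. These sets move monotonically:
\begin{equation}\label{eq:monotone}
\text{if } s<s',\ j\in J(s)\text{ and }j'\in J(s'),\text{ then }j\le j'.
\end{equation}
For suppose that $j'<j$. Then $u_j$ and $u_{j'}$ are positive at both times. Their ratio $u_j/u_{j'}$ is greater than $1-\eps$ at $s$ and less than $(1-\eps)^{-1}$ at $s'$. On the other hand, it is a constant multiple of $(y+j-j')/y$, where $y$ and $y+j-j'$ are integers in $[1,K]$ that decrease with time. So it grows by a factor of at least $1+K^{-2}$ from $s$ to $s'$. This contradicts the choice of $\eps$.

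Call $s$ \emph{covered} if $u(s)\ge1$. At most $\delta n+C$ marks affect the first $n$ steps. By \eqref{eq:monotone}, the number of times with $\#J(s)>1$ is at most the number of these marks. For each mark $j$, the covered times $s\ge T'$ with $J(s)=\{j\}$ form an interval, by \eqref{eq:monotone} and because $u_j$ is decreasing on its support. On this interval $a_s$ is $1$ if $s\equiv j\bmod L$, and $0$ otherwise. So all but $2L$ of its steps are tiled by clocked blocks.

A \emph{gap} is a maximal interval of at least $K$ integers on which $\theta<1$. If $s$ is not covered, then $s-T-1$ lies in a gap. At most $n/K+C$ gaps arise in this way. By Theorem \ref{thm:marker}(3), a periodic block starts at every time that is at least $T$ from both ends of its gap. So the uncovered times belonging to one gap lie, with at most $2T+N+1$ exceptions, in a single run of consecutive periodic blocks within the gap. Discard the clocked blocks that meet these runs. This leaves at most $2L$ further single steps for each gap. In total there are at most
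\[ (2L+1)\delta n+(2T+N+2L+1)n/K+C\le4L\delta n+C \]
single steps, as claimed.

\smallskip
\emph{Counting.} There are at most $C\cdot3^{n/L+4L\delta n}$ possible sequences of types of blocks. The increment of $v$ has at most $\lambda_0^L$ possible values over a clocked block, by \eqref{eq:increment}. It has at most $e^{\delta N}$ over a periodic block, and at most $\#S$ over a single step. So as the orbit varies, $v_0^{-1}v_n$ takes at most
\[ C\bigl(3^{1/L}\lambda_0\,e^\delta\,(3\,\#S)^{4L\delta}\bigr)^n \]
values. If $\tilde x_0\in D$ and $\tilde x_n\in\gamma D$, then $v_0^{-1}v_n$ determines $\gamma$ up to a bounded number of choices. By \eqref{eq:delta}, $\sigma_\infty(g)<\lambda$.
\end{proof}

\part{The obstruction in $K$-theory}\label{part:K}

Keep $\phi$ and $\Gamma$ as above, and grade $\Gamma$ by the exponent of $t$. Fix $\mu>\rho(f)$, so that in particular $\mu>1$. Let $\cA$ be the ring of series
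\[ a=\sum_{\deg\gamma\ge0}n_\gamma\gamma,\qquad n_\gamma\in\Z,\qquad \|a\|=\sum|n_\gamma|\,\mu^{-\deg\gamma}<\infty. \]
It is complete, and each series has finitely many terms of each degree. The degree zero part is $\Lambda=\Z\pi$, and $\cA_+$ denotes the ideal of series with no terms of degree zero. The norm of a matrix is its largest column sum.

A square matrix $1-B$ is \textbf{small} if $B$ has entries in $\cA_+$ and the real matrix $(\|B_{ij}\|)$ has spectral radius less than $1$. The second condition holds, for instance, if $\|B\|<1$. Small matrices are invertible. Define
\[ \Ob_\mu=K_1(\cA)\big/\langle\,K_1(\Lambda),\ \text{small matrices}\,\rangle. \]

We use right modules and column vectors. We record a $\phi$-semilinear map $v\mapsto A\phi(v)$ of based free $\Lambda$-modules by the matrix $At$, which is homogeneous of degree one. Composition is then matrix multiplication. Let $C_*$ be the cellular chain complex of $\widetilde M$. The lift $\tilde f$ gives a chain map $F$ of $C_*\otimes_\Lambda\cA$, homogeneous of degree one.

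The $\ell^1$-norm of the chain underlying a word is at most the length of the word. So for large $L$, the map $F^L$ is chain homotopic to a chain map $E$ with $\|E\|<1$. Since $(1-F)(1+F+\dots+F^{L-1})\simeq1-E$, the map $1-F$ is a chain homotopy equivalence.

Recall that a self-equivalence of a finite complex of projective modules has a torsion in $K_1$ \cite{Gersten}. The torsion is natural in the ring, additive in short exact sequences, and invariant under homotopy and under conjugation by equivalences. For an automorphism it is the alternating sum of the classes in each degree.

\begin{thmx}\label{thm:B}
If $\mu>\rho(f)$, the torsion of $1-F$ is zero in $\Ob_\mu$.
\end{thmx}

\section{Rounding}

A \textbf{monomial} is a $d\times d$ matrix $\gamma e_{ij}$, where $\gamma\in\Gamma$ has nonnegative degree and $e_{ij}$ is a matrix unit. A set $\Sigma$ of monomials is \textbf{thin} if it contains the $e_{ii}$, is closed under nonzero products, and satisfies $\sum_{b\in\Sigma}\|b\|<\infty$. The matrices supported on $\Sigma$ then form a closed subring $\cB$ of $M_d(\cA)$. The next proof rounds real power series to integral ones, a device familiar from \cite{Harbater}.

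\begin{lem}[Step 1 of Theorem \ref{thm:B}]\label{lem:round}
If $\Sigma$ is thin, the map $K_1(\cB)\to K_1(\cA)\to\Ob_\mu$ is zero.
\end{lem}

\begin{proof}
Matrix rings over $\cB$ are rings of the same kind, so it is enough to consider a unit $u\in\cB$. Dividing by its degree zero part, we may assume that this part is $1$. Choose $N$ so that the monomials of $\Sigma$ of degree at least $N$ have total norm less than $1/10$. If $b\in\Sigma$ has positive degree, then $1+b$ is small and is a unit of $\cB$. Multiplying $u$ by finitely many factors $(1+b)^{\pm1}$, one degree at a time, we may assume that $u-1$ has no terms of degree less than $N$.

Let $\cB_\R$ be the version of $\cB$ with real coefficients. For $s\in[0,1]$, multiplying the terms of degree $n$ by $s^n$ is a ring endomorphism of $\cB_\R$. This gives a continuous path of units $u(s)$ from $1$ to $u$. Choose $0=s_0<\dots<s_l=1$ with $\|u(s_i)^{-1}u(s_{i+1})-1\|<1/10$. For each $i$ there is an element
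\[ k_i=1+\sum_{b\in\Sigma,\ \deg b\ge N}c_b\,b,\qquad 0\le c_b<1, \]
such that $u_i=u(s_i)k_i$ has integer coefficients. Indeed, the coefficient of $b$ in the product is $c_b$ plus a quantity determined by the choices in lower degrees. We have $\|k_i-1\|<1/10$ and $k_0=k_l=1$.

Each $u_i$ is a unit of $\cB_\R$. Its inverse is given by the formal geometric series, so it also has integer coefficients. Moreover
\[ \|u_i^{-1}u_{i+1}-1\|\le\tfrac{10}{9}\bigl(\tfrac{11}{10}\bigr)^2-1<1. \]
So $u$ is the product of the small matrices $u_i^{-1}u_{i+1}$.
\end{proof}

If $\pi$ is large, the monomials in $F$ need not lie in any thin set. This is where Theorem \ref{thm:A} is needed.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $\rho(f)<\lambda<\mu$, and take $g\colon Y\to Y$, with $Y=M\times Q$, from Theorem \ref{thm:A}. By invariance of the torsion, we may compute it using any triangulation of $Y$ and any simplicial approximation to $g$.

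Choose a compact set $D\subset\widetilde Y$ such that every closed unit ball lies in a translate of $D$, and choose $l$ with $\sigma(g^l)\le\lambda^l$. By uniform continuity there is $\eps>0$ such that every $\eps$-pseudo-orbit $y_0,\dots,y_l$ of $\tilde g$ ends within distance $1$ of $\tilde g^l(y_0)$. If $y_0\in\gamma D$, then $y_l$ lies in one of the translates of $D$ that meet $\tilde g^l(\gamma D)$. So the $\eps$-pseudo-orbits of length $n$ starting in $D$ end in a union of at most $C\lambda^n$ translates of $D$.

Triangulate $Y$ finely, and let $F$ now denote the chain map of a simplicial approximation to $g$, defined on a subdivision. Regard $\partial$ and $F$ as $d\times d$ matrices, where $d$ is the total number of simplices. Let $\Sigma_0$ consist of the $e_{ii}$ and all nonzero products of monomials appearing in $\partial$ or $F$. A product of degree $n$ comes from a sequence of simplices in $\widetilde Y$. Each simplex either is a face of the previous one or appears in its image, and the second case happens $n$ times. If the mesh is small, such a sequence gives an $\eps$-pseudo-orbit of length $n$. The product is determined by $n$ and the first and last simplices. So $\Sigma_0$ has at most $C\lambda^n$ elements of degree $n$, and
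\[ Z_0=\sum_{b\in\Sigma_0}\|b\|<\infty. \]

We must enlarge $\Sigma_0$ to support a homotopy inverse to $1-F$. Since $\lambda>\rho(f)$, there are $L$, a chain map $E_0$, and a chain homotopy $h_0$, both homogeneous of degree $L$, with
\[ F^L-E_0=\partial h_0+h_0\partial,\qquad\|E_0\|\le(\lambda/\mu)^L. \]
Put $E=E_0^n$ and $h=\sum_{i=0}^{n-1}F^{iL}h_0E_0^{n-1-i}$, so that $F^{nL}-E=\partial h+h\partial$. The matrices $E$ and $h$ involve at most $Cn\lambda^{nL}$ monomials, all of degree $nL$. Fix $n$ so large that these monomials have total norm $Z_1<1/Z_0$. Together with $\Sigma_0$, they generate a set $\Sigma$ of total norm at most $Z_0\sum_{j\ge0}(Z_1Z_0)^j$. So $\Sigma$ is thin.

The corresponding ring $\cB$ contains $\partial$, $F$, $h$, $(1-E)^{-1}$, and the projections $p_k$ onto the $k$-simplices. Therefore $1-F$ is a self-equivalence of the complex of projective $\cB$-modules $p_k\cB$. Tensoring this complex over $\cB$ with $\cA^d$ gives $C_*(\widetilde Y)\otimes_\Lambda\cA$. So the torsion of $1-F$ comes from $K_1(\cB)$, and Lemma \ref{lem:round} applies.
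\end{proof}

\section{From small matrices to slow modules}

Let $P$ be a based free $\Lambda$-module with a semilinear endomorphism $F$. Let $\abs(F)$ be the integer matrix obtained by replacing each entry of $F$ by the sum of the absolute values of its coefficients. We call $(P,F)$ \textbf{slow} if $\spr\abs(F)\le\mu$. A block triangular endomorphism with slow diagonal blocks is slow. An \textbf{elementary change of basis} is a product of elementary matrices over $\Lambda$, possibly followed by a reordering. The passage between polynomial matrices and companion matrices used below is standard in symbolic dynamics, see \cite{KOR}.

\begin{prop}\label{prop:slow}
Let $(P_0,F)$ be a based free module with a semilinear endomorphism. Suppose that $1-F$ is invertible over $\cA$ and is zero in $\Ob_\mu$. Then $F$ extends to a semilinear endomorphism $\hat F$ of a based free module $P_0\oplus P'$, such that both $P_0\oplus P'$ and its quotient $P'$ become slow after elementary changes of basis.
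\end{prop}

\begin{proof}
Put $u=1-F$. Let $H\subset GL(\cA)$ be generated by the conjugates of small matrices by elements of the elementary group $E(\Lambda)$. If $a\in\cA_+$ and $i\ne j$, the matrix $1+ae_{ij}$ is small. Hence $E(\cA)\subset H\cdot E(\Lambda)$. Taking degree zero parts is a retraction $\cA\to\Lambda$ that kills $H$ and $u$. So the hypothesis implies first that $u\in H\cdot E(\cA)$, and then that $u\in H$.

Stabilize $u$ to a $d\times d$ matrix $u'=u\oplus1$ for which this factorization takes place in size $d$. A small matrix is a limit of small matrices with \emph{polynomial} entries, meaning entries with finitely many terms. Its inverse $(1-B)^{-1}=\prod_{i\ge0}(1+B^{2^i})$ is a limit of products of small matrices. Approximating $(u')^{-1}$, we find
\[ p=p_1\cdots p_l,\qquad p_i=c_is_ic_i^{-1},\qquad c_i\in E_d(\Lambda), \]
where the $s_i$ are small and polynomial, and $pu'$ is also small and polynomial.

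Put $x=t^{-1}$. For a polynomial matrix $q=1-B$, where the terms of $B$ have degrees between $1$ and $N$, define
\[ P(q,N)=\Lambda[x]^d\big/\,qx^N\Lambda[x]^d. \]
This is $\Lambda$-free on the elements $e_ax^i$ with $1\le a\le d$ and $0\le i<N$. Right multiplication by $x$ is a $\phi$-semilinear endomorphism. We need four properties of this construction.
\begin{enumerate}
\item $P(u',1)$ is the direct sum of $(P_0,F)$ and a module $Z$ with the zero endomorphism.
\item If $q$ is small, then $P(q,N)$ is slow. Indeed, choose $w_a>0$ with $\sum_bw_b\|B_{ba}\|\le w_a$, and give $e_ax^i$ the weight $w_a\mu^i$. Since $e_ax^N=Be_ax^N$ in the quotient, the endomorphism multiplies weights by at most $\mu$.
\item If $c\in E_d(\Lambda)$, left multiplication by $c$ is an isomorphism $P(q,N)\to P(cqc^{-1},N)$. Its matrix is block diagonal with blocks $\phi^i(c)$, so it is elementary.
\item There is an exact sequence
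\[ 0\to P(\phi^N(q'),N')\xrightarrow{\ qx^N\ }P(qq',N+N')\to P(q,N)\to0, \]
because $qq'x^{N+N'}=qx^N\phi^N(q')x^{N'}$. The basis of the middle term differs from the concatenation of the other two bases by a unitriangular matrix.
\end{enumerate}
The automorphism $\phi$ preserves small matrices and elementary matrices. Let $N$ be the sum of the degrees of the $p_i$, and apply (4) with $q=\phi^{-N}(p)$, $q'=\phi^{-N}(u')$ and $N'=1$. The middle term is slow by (2), and it contains $P_0\oplus Z$ by (1). Write it as $P_0\oplus P'$ using the concatenated basis. By (4), the quotient $P'$ is an iterated extension of $Z$ and modules of the form $P(\phi^{n_i}(p_i),N_i)$. By (2) and (3), each of these becomes slow after an elementary change of basis. Hence so does $P'$.
\end{proof}

\part{Realization by handles}\label{part:handles}

Together with Corollary \ref{cor:lower}, the following result proves Theorem \ref{thm:main}.

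\begin{thmx}\label{thm:C}
If $m\ge6$ and $\mu>\max\{\rho(f),\rho(f^{-1})\}$, then $f$ is isotopic to a Smale diffeomorphism of entropy at most $\log\mu$.
\end{thmx}

\section{Moving handles}

Choose a handle decomposition of $M$ with one $0$-handle and one $m$-handle. Let $M_k$ be the union of the handles of index at most $k$, with collars inserted so that $M_{k-1}\subset\Int M_k$. We identify the groups $\Pi_k$ of the associated CW complex with $\pi_k(M_k,M_{k-1})$. Suppose that a diffeomorphism $g$ carries $M_{k-1}$ and $M_k$ into their interiors, and that the images of the cores of the $k$-handles are transverse to the cocores. The \textbf{geometric intersection matrix} $G_k$ then counts these intersections without signs. We use the following theorem, which has no hypothesis on the fundamental group.

\begin{thm}[{\cite[\S1]{SS}}]\label{thm:fit}
Suppose that $g(M_k)\subset\Int M_k$ for all $k$, and that the images of the cores are transverse to the cocores. Then $g$ is isotopic to a Smale diffeomorphism of entropy $\log\max_k\spr G_k$.
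\end{thm}

From now on $m\geq6$, and we put $V=M_{m-3}$. We change the decomposition by creating cancelling pairs and by sliding handles. For $1\le k\le m-3$, a slide multiplies the class of one $k$-handle by any prescribed letter belonging to another. We change the diffeomorphism by the following moves, cf.\ \cite{SS,Maller}.

\begin{lem}\label{lem:moves}
Let $1\le k\le m-3$ and $B=M_k$. Let $A$ be the union of $M_{k-1}$ and some, possibly none, of the $k$-handles, and let $e$ range over the other $k$-handles. Suppose that $g(A)\subset\Int A$. Each of the following can be achieved by an isotopy of $g$ fixed on $A$. In (2) and (3) we assume, and preserve, the conclusion of (1).
\begin{enumerate}
\item We can arrange that $g(B)\subset\Int B$.
\item Suppose that $k\le m-4$ and $y$ is a letter of $\pi_{k+1}(M_{k+1},B)$. We can multiply one class $g_*e\in\pi_k(B,A)$ by $\partial y$. During the isotopy the core of $e$ sweeps out $y$, and the other cores do not move.
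\item Suppose we are given a word for each class $g_*e\in\pi_k(B,A)$. We can arrange that the image of the core of $e$ meets the cocore of each $e'$ transversely, at most as often as $e'$ appears in the word. The isotopy is ambient and supported in $\Int B$.
\end{enumerate}
If $g(V)\subset\Int V$, all of these can be ambient isotopies supported in $\Int V$.
\end{lem}

\begin{proof}
(1) By general position, the images of the $k$-dimensional cores miss the cocores of handles of higher index. Push them out of those handles, starting with the highest index. Then shrink $B$ towards the union of $A$ and the cores.

(2) The core of the relevant $(k+1)$-handle, extended slightly into $B$, is a disc that misses $g(B)$ and has its boundary in $\Int B$. Join this boundary to the image of the core of $e$ by an arc in $\Int B$. Since $g(B)$ has a spine of codimension at least $3$, the arc can be chosen in any homotopy class, with interior disjoint from $g(A)$ and from the images of the cores. Push a small piece of the image of the core along the arc and across the disc, with the required orientation. Then shrink $B$ again.

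(3) Suppose that $k\le2$. The image of the core is homotopic in $B$, rel boundary, to a disc that meets the cocores once for each letter. The spine of $g(A)$ has dimension at most $2$, and the track of the homotopy has dimension at most $3$. As $m\ge6$, we can push the discs and the homotopy off the interior of $g(A)$. This takes place inside $A$, so it creates no intersections with the cocores in question. As $2k+2\le m$, a generic homotopy of the discs is an isotopy. Extend it to an ambient isotopy.

Suppose that $k\ge3$. Then $\pi_k(B,A)=H_k(\widetilde B,\widetilde A)$ is free over $\Z\pi$, and the coefficients of $g_*e$ are intersection numbers in the universal cover. If there are too many intersection points, two of them have the same group element and opposite signs. Their Whitney circle is null-homotopic in $B$. The cores, the cocores and the spine of $g(A)$ all have codimension at least $3$. So there is a Whitney disc in $\Int B\setminus g(A)$ whose interior misses the cocores and the images of the cores. The Whitney move removes the pair.
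\end{proof}

\section{One index at a time}

Say that $g$ is \textbf{good through index $k$} if $g(M_i)\subset\Int M_i$ and $\spr G_i<\mu$ for all $i\le k$. Any diffeomorphism can be isotoped to contract $M_0$ towards its center, which we take as base point. It is then good through index $0$.

\begin{prop}[Step 1 of Theorem \ref{thm:C}]\label{prop:index}
Let $1\le k\le m-4$. Suppose that $\rho(g)<\mu$ and that $g$ is good through index $k-1$. After changing the decomposition between $M_{k-1}$ and $M_{k+1}$, we can isotope $g$, keeping it fixed on $M_{k-1}$, to be good through index $k$. If $g(V)\subset\Int V$, the isotopy can be ambient and supported in $\Int V$.
\end{prop}

\begin{proof}
We first find $n$ such that, for every $k$-handle $e$, the class
\[ g^n_*e\in\pi_k(M,M_{k-1})=\Pi_k/\partial\Pi_{k+1} \]
is represented by a word of length less than $\mu^n$.

Let $b$ be a cellular model of $g$ that agrees with $g$ on $\Pi_i$ for $i<k$ and on $\pi_k(M,M_{k-1})$. Choose $\lambda<\mu$ greater than $\rho(g)$ and $\spr G_{k-1}$. If $k\ge2$, then $|b_*^iy|\le C\lambda^i|y|$ for $y\in\Pi_{k-1}$. By Lemma \ref{lem:efficient} there is a based cellular homotopy from a map $c$ with $|c|\le\lambda^L$ to $b^L$. Taking tracks under this homotopy gives a function $H\colon\Pi_{k-1}\to\Pi_k$ with
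\[ |Hy|\le C|y|,\qquad b_*^Lz\equiv c_*z\cdot H(\partial z)\pmod{\partial\Pi_{k+1}}\quad\text{for }z\in\Pi_k. \]
This is the homotopy formula of \cite{Whitehead}. The estimate holds because the track of a word is a product of translates of the tracks of its letters. For $k=1$ the term $H(\partial z)$ is absent.

Put $z_0=e$ and $z_{i+1}=c_*z_i\cdot H(\partial z_i)$. Then $z_i$ represents $g_*^{iL}e$, and $\partial z_i=b_*^{iL}\partial e$. Therefore
\[ |z_{i+1}|\le\lambda^L|z_i|+C\lambda^{iL}. \]
So $|z_i|\le C(i+1)\lambda^{iL}$, and we can take $n=iL$ with $i$ large.

For each $k$-handle $e=e_0$ and each $0<j<n$, create a cancelling pair of handles of indices $k$ and $k+1$. The new $k$-handle $e_j$ is trivial in $\pi_k(M,M_{k-1})$. Slide it over the old $k$-handles until its class there is $g_*^je$. In $\pi_k(M,M_{k-1})$ we now have $g_*e_j=e_{j+1}$ for $j<n-1$, while $g_*e_{n-1}$ is a word of length less than $\mu^n$ in the old handles.

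Apply Lemma \ref{lem:moves} with $A=M_{k-1}$. Parts (1) and (2) make these equations hold in the new group $\Pi_k$, and part (3) realizes them geometrically. The column sums of $G_k^n$ are then less than $\mu^n$.
\end{proof}

Applying this from both ends of the decomposition leaves a single index, which carries the obstruction of Part \ref{part:K}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Apply Proposition \ref{prop:index} to $f^{-1}$ and the dual decomposition, for $k=1,2$. The result is a diffeomorphism $g$ isotopic to $f$ with $g(M_k)\subset\Int M_k$ for $k\ge m-3$ and $\spr G_k<\mu$ for $k\ge m-2$. These properties depend only on $g^{-1}$ and the handles outside $\Int V$. So they survive ambient isotopies supported in $\Int V$ and changes to the decomposition of $V$. All further changes are of this kind.

Next use Proposition \ref{prop:index} to make $g$ good through index $m-4$. Put $j=m-3$. Now $g$ preserves the whole filtration, so it induces a chain map $F$ on the modules $C_k=H_k(\widetilde M_k,\widetilde M_{k-1})$, and $\abs(F_k)\le G_k$ entrywise. Form $\cA$ and $\Ob_\mu$ using $g$. For $k\ne j$ the matrix $1-F_k$ is small. Since $1-F$ is a chain homotopy equivalence, the remaining matrix $1-F_j$ is invertible too. By Theorem \ref{thm:B}, it is zero in $\Ob_\mu$. Proposition \ref{prop:slow} gives an extension $\hat F$ of $F_j$ to $C_j\oplus P'$.

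Put $A=M_{j-1}$. In $V\setminus A$, create one trivial cancelling pair of indices $j-1$ and $j$ for each basis element of $P'$. Let $B$ be the union of $A$ and the new $(j-1)$-handles. The exact sequence
\[ 0\to H_j(\widetilde V,\widetilde A)\to H_j(\widetilde V,\widetilde B)\xrightarrow{\ \partial\ }H_{j-1}(\widetilde B,\widetilde A)\to0 \]
is the based sequence $0\to C_j\to C_j\oplus P'\to P'\to0$. By Lemma \ref{lem:moves}(1) we may assume that $g(B)\subset\Int B$. Then $g$ acts on this sequence, and it acts on $C_j$ by $F_j$.

An isotopy as in Lemma \ref{lem:moves}(2) changes the action on the middle term by $h\partial$, where $h$ sends one basis element of $P'$ to an arbitrary letter and sends the others to zero. Repeating this move, we can obtain any extension of $F_j$. We choose $\hat F$.

Slide the $j$-handles over each other, and the new $(j-1)$-handles over each other, to realize the elementary changes of basis that make $C_j\oplus P'$ and $P'$ slow. Since $j-1\ge2$, the spaces $\widetilde A$ and $\widetilde B$ are simply connected. By the Hurewicz theorem,
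\[ \pi_{j-1}(B,A)=P',\qquad\pi_j(V,B)=C_j\oplus P'. \]
Apply Lemma \ref{lem:moves}(3), first to $A\subset B$ and then to $B\subset V$, and perturb slightly to make any remaining intersections transverse. Then $\spr G_j\le\mu$. The new matrix $G_{j-1}$ is block triangular, because $g(A)\subset\Int A$. One diagonal block is the old $G_{j-1}$, and the other is bounded by the matrix of the slow module $P'$. So $\spr G_{j-1}\le\mu$ as well. The other matrices have not changed, and Theorem \ref{thm:fit} finishes the proof.
\end{proof}

\end{document}
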